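\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{combelow}
\usepackage{enumitem}
\setenumerate{label={\rm(\alph{*})}}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\R^{n\times m}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\clc}{\conv_{\mathrm{lc}}}
\newcommand{\crc}{\conv_{\mathrm{rc}}}
\newcommand{\cqc}{\conv_{\mathrm{qc}}}
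\newcommand{\cpc}{\conv_{\mathrm{pc}}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\eps}{\varepsilon}

\title{\textsc{\textbf{Minimal rank-one convex hulls with interior:\\ the $N$-gradient problem in every dimension}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the least number of $n\times m$ matrices whose rank-one convex hull has an interior point is $\binom{n+m}{n}$. The bound is attained by an open set of configurations without rank-one connections, and each of them carries exact Lipschitz solutions for an open set of affine boundary data. With $n+m-1$ fewer matrices, the hull is generically trivial. The proof starts from a family of explicit semialgebraic hulls that exists in every dimension. For symmetric matrices, the least number is a Catalan number.
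\end{abstract}

\section{Introduction}

Maps with finitely many gradients are the simplest model of microstructure, and a basic test for the method of convex integration. Given a finite set $K\subset\M$, a matrix $A$ and a bounded open set $\Omega\subset\R^m$, one looks for a Lipschitz map $u\colon\R^m\to\R^n$ with
\begin{equation}\label{eq:inclusion}
\nabla u\in K\ \text{ a.e.\ in }\Omega,\qquad u(x)=Ax\ \text{ outside }\Omega .
\end{equation}
Approximate solutions exist exactly when $A$ lies in the quasiconvex hull of $K$, a set which is rarely known. Exact solutions are usually built from the following smaller hull \cite{MS03,Ki03}.

\begin{definition}
A function $f\colon\M\to\R$ is \emph{rank-one convex} if it is convex on every line whose direction has rank one. For compact $K$, the \emph{rank-one convex hull} $\crc K$ is the set of matrices $A$ such that $f(A)\le\max_K f$ for all such $f$. Two matrices are \emph{rank-one connected} if their difference has rank one.
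\end{definition}

The interesting sets $K$ are those without rank-one connections. If such a set has at most four elements, then every Lipschitz map on a domain with gradient in $K$ is affine \cite{CK02}. Nevertheless, four $2\times2$ matrices can have a nontrivial hull, as Tartar's square shows \cite{Ta93}. Kirchheim and Preiss found five symmetric $2\times2$ matrices which carry non-affine solutions \cite[Chapter 4]{Ki03}; see also \cite{Po10,FS18}. These celebrated numbers belong to the plane. For general $n$ and $m$, Kirchheim \cite{Ki01} constructed finite sets which carry non-affine solutions and keep this property under perturbation. His argument does not identify the optimal number of matrices. This leads to our main question.

\begin{question}\label{q:main}
How many $n\times m$ matrices are needed for the hull to have an interior point, or for \eqref{eq:inclusion} to be solvable for an open set of matrices $A$?
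\end{question}

We answer it in every dimension. Throughout, $n,m\ge2$ and
\[
D\coloneqq\binom{n+m}{n}.
\]

\begin{theorem}\label{thm:main}~
\begin{enumerate}
\item If $K\subset\M$ has fewer than $D$ elements, then its rank-one convex and quasiconvex hulls lie in an algebraic hypersurface. In particular, \eqref{eq:inclusion} has no solution for almost every $A$.
\item There are nonempty open sets $\mathcal O\subset(\M)^D$ and $V\subset\M$ such that every $K\in\mathcal O$ consists of $D$ matrices without rank-one connections, satisfies $V\subset\crc K$, and makes \eqref{eq:inclusion} solvable for all $A\in V$ and all $\Omega$. The gradient of every such solution takes each of the $D$ values on a set of positive measure.
\end{enumerate}
\end{theorem}

Part (a) is a dimension count. The content of the theorem is that this count is the only obstruction. Just below the threshold, the hull of a typical set collapses completely. We call a property \emph{generic} if it holds outside the zero set of a nonzero polynomial.

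\begin{theorem}\label{thm:generic}
A generic set $K$ of $N\le D-(n+m-1)$ matrices satisfies $\crc K=K$. If $N\le D-nm-1$, then generically the quasiconvex hull equals $K$ as well.
\end{theorem}

For example, fifteen generic $3\times3$ matrices have a trivial rank-one convex hull, nineteen never have a hull with interior, and twenty can carry solutions for an open set of data. For $n=m=2$ the first bound is optimal, since Tartar's square persists under perturbation \cite{MS03,Sz05}. Together, the two theorems show that the least size of a set which carries solutions of \eqref{eq:inclusion} with $A\notin K$, and continues to do so under perturbation, lies between $D-nm$ and $D$.

Our starting point is a class of hulls that can be computed exactly. Meroni and Rai\cb{t}\u{a} \cite{MR25} recorded the conjecture of Sturmfels that hulls of finite sets are semialgebraic, and proved it for triangular $2\times2$ matrices. Related results concern diagonal matrices \cite{MP98} and other cones of directions \cite{AG18,BKMN26}. In all of these, the cone is a finite union of linear spaces. We do not address the conjecture for arbitrary sets, but we verify it for a family with the full rank-one cone, in every dimension.

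\begin{theorem}\label{thm:semialg}
Let $(x_i,y_i)$, $i=1,\dots,n+m$, be a basis of $\R^m\times\R^n$ such that any $m$ of the $x_i$ are linearly independent. For an $m$-element set $I$ of indices, let $P_I\in\M$ be the matrix with $P_Ix_i=y_i$ for all $i\in I$. For every subset of these $D$ matrices, the lamination, rank-one convex, quasiconvex and polyconvex hulls coincide. They are described by $D$ explicit polynomials of degree at most $\min(n,m)$. The hull of all $D$ matrices has nonempty interior.
\end{theorem}

The matrices $P_I$ have many rank-one connections, and the main work lies in removing them without adding points or losing solvability. The idea of passing from a set with connections to a nearby set without them is due to Kirchheim and Preiss \cite{Ki01,Ki03}.

Finally, we determine the threshold in the space $\Sym_n$ of symmetric $n\times n$ matrices. Let $\Cat_k=\frac1{k+1}\binom{2k}{k}$ be the $k$th Catalan number.

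\begin{theorem}\label{thm:sym}
The least size of a set $K\subset\Sym_n$ whose rank-one convex hull has nonempty interior in $\Sym_n$ is $\Cat_{n+1}$. It is attained by sets without rank-one connections.
\end{theorem}

The sequence begins with $5,14,42$, so its first term is the number of Kirchheim and Preiss. In the symmetric case our result concerns only the hull, and we do not construct exact solutions.

\paragraph{Structure of the paper.}
Section \ref{sec:background} fixes notation, proves Theorem \ref{thm:main}(a), and states the two results on hulls that we quote. Section \ref{sec:interp} computes the hulls of Theorem \ref{thm:semialg}. In Section \ref{sec:stable} we deform them to obtain Theorem \ref{thm:main}(b). Generic sets are the subject of Section \ref{sec:generic}, and symmetric matrices of Section \ref{sec:sym}. Section \ref{sec:open} lists what is left open.

\section{Background}\label{sec:background}

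We refer to \cite{Da08,Ki03} for the standard facts below. A set is \emph{lamination convex} if it contains the segment between any two of its points that are rank-one connected. The \emph{lamination hull} $\clc E$ is the smallest such set containing $E$. A rank-one convex function is continuous, and it has the same supremum on $E$ and on $\clc E$. We write $(Y,W)$ for the open segment between two matrices and $B(W,\rho)$ for the open ball.

Minors are best handled through Pl\"ucker coordinates. For $X\in\M$, let
\[
\widehat X\in\Lambda^m\R^{m+n}\cong\R^D
\]
be the wedge product of the columns of $\left(\begin{smallmatrix}\mathrm{Id}\\X\end{smallmatrix}\right)$. Its coordinates $\widehat X_I$ are indexed by the $m$-element subsets $I$ of $\{1,\dots,n+m\}$. The coordinate with index $I_0=\{1,\dots,m\}$ equals $1$, and we denote this coordinate functional by $\omega$. The other coordinates are, up to sign, the minors of $X$ of all orders. These $D$ polynomials are linearly independent. Every decomposable $m$-vector $\xi$ with $\omega(\xi)=1$ equals $\widehat X$ for a unique $X$.

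\begin{lemma}\label{lem:segment}
Let $0<\theta<1$. Then $\widehat X=\theta\widehat Y+(1-\theta)\widehat W$ if and only if $X=\theta Y+(1-\theta)W$ and $\rank(Y-W)\le1$.
\end{lemma}
\begin{proof}
Minors are affine on rank-one lines, which gives one direction. Conversely, the minors of order one give the formula for $X$. Every $2\times2$ minor $\mu$ then satisfies
\[
\mu(X)=\theta\mu(Y)+(1-\theta)\mu(W)-\theta(1-\theta)\mu(Y-W),
\]
and hence $\mu(Y-W)=0$.
\end{proof}

The \emph{polyconvex hull} of a compact set is $\cpc K=\{X\colon\widehat X\in\conv\widehat K\}$. The quasiconvex hull $\cqc K$ enters this paper only through the inclusions
\begin{equation}\label{eq:chain}
\clc K\subset\crc K\subset\cqc K\subset\cpc K .
\end{equation}
Since minors are null Lagrangians, a solution of \eqref{eq:inclusion} satisfies
\begin{equation}\label{eq:average}
\widehat A=\frac1{|\Omega|}\int_\Omega\widehat{\nabla u}\,\mathrm dx .
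\end{equation}
Thus $A\in\cpc K$.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
If $K$ has fewer than $D$ elements, a nonzero linear functional $\ell$ vanishes on $\widehat K$. Then $X\mapsto\ell(\widehat X)$ is a nonzero polynomial which vanishes on $\cpc K$.
\end{proof}

Suppose now that $K=\{K_I\}$ has $D$ elements and that $\widehat K$ is a basis. We define the \emph{barycentric coordinates} $\lambda_I$ by
\[
\widehat X=\sum_I\lambda_I(X)\widehat K_I .
\]
They sum to $1$, and $\cpc K=\{\lambda_I\ge0\text{ for all }I\}$. Each $\lambda_I$ is a nonzero polynomial that is affine in every entry of $X$. It is therefore harmonic, and it cannot have a local minimum with value $0$. Consequently
\begin{equation}\label{eq:interior}
\inter\cpc K=\{X\colon\lambda_I(X)>0\text{ for all }I\}.
\end{equation}

\subsection{Localization and convex integration}

The first result we quote says that rank-one convex hulls are determined locally.

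\begin{theorem}[{\cite[Theorem 4.7]{Ki03}}]\label{thm:local}
If $K$ is compact and $B$ is a ball, then
\[
B\cap\crc K\subset\crc\big((B\cap K)\cup(\partial B\cap\crc K)\big).
\]
\end{theorem}

In particular, the restriction of a rank-one convex function to $\crc K$ has no strict local maximum outside $K$.

The second result produces exact solutions. For an open set $U$, let $\crc U$ be the union of the hulls of its compact subsets.

\begin{theorem}[{\cite[Theorem 3.2]{MS03}}]\label{thm:MS}
Let $K$ be compact. Let $U_0,U_1,\dots$ be bounded open sets such that $U_k\subset\crc U_{k+1}$ for all $k$ and $\sup_{X\in U_k}\operatorname{dist}(X,K)\to0$. Then \eqref{eq:inclusion} has a solution for every $A\in U_0$ and every $\Omega$.
\end{theorem}

Such a sequence is called an \emph{in-approximation} of $K$.

\section{Interpolation sets}\label{sec:interp}

Let $v_i=(x_i,y_i)$ and $P_I$ be as in Theorem \ref{thm:semialg}. We call $P=\{P_I\}$ an \emph{interpolation set}. Put $v_I=\bigwedge_{i\in I}v_i$ and $\Delta_I=\det(x_i)_{i\in I}\neq0$. The graph of $P_I$ is spanned by the $v_i$ with $i\in I$, so
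\begin{equation}\label{eq:vI}
v_I=\Delta_I\widehat P_I .
\end{equation}
Hence $\widehat P$ is a basis. Wedging $\widehat X$ with the vectors $v_j$, $j\notin I$, gives the barycentric coordinates:
\[
\lambda_I(X)=\frac{\det\,(y_j-Xx_j)_{j\notin I}}{\det\,(y_j-P_Ix_j)_{j\notin I}} .
\]
If $I$ and $J$ share $m-1$ elements, then $P_I$ and $P_J$ are distinct and agree on a hyperplane. They are therefore rank-one connected.

The following statement is a precise form of Theorem \ref{thm:semialg}. Its proof is the deletion--contraction recursion of matroid theory, read as a lamination.

\begin{proposition}\label{prop:interp}
Let $\mathcal B$ be a nonempty family of index sets and let $K=\{P_I\colon I\in\mathcal B\}$. Then all four hulls in \eqref{eq:chain} are equal to
\[
\{X\colon\lambda_I(X)\ge0\text{ for }I\in\mathcal B,\ \ \lambda_I(X)=0\text{ for }I\notin\mathcal B\}.
\]
For $K=P$, this set has nonempty interior.
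\end{proposition}
\begin{proof}
The displayed set is $\cpc K$. We show that each of its points $X$ lies in $\clc K$, by induction on the size of the \emph{support} $\{I\colon\lambda_I(X)>0\}$. If the support has one element, then $X\in K$. Otherwise some index $i$ belongs to some, but not all, members of the support. Set
\[
\xi'=\sum_{I\ni i}\lambda_I(X)\widehat P_I,\qquad \xi''=\sum_{I\not\ni i}\lambda_I(X)\widehat P_I .
\]
Consider the linear map of $\R^{m+n}$ which multiplies $v_i$ by $s$ and fixes the other basis vectors. By \eqref{eq:vI}, it sends $\widehat X$ to $s\xi'+\xi''$, so this $m$-vector is decomposable for every $s$. Taking $s=0$, and then dividing by $s$ and letting $s\to\infty$, we see that $\xi''$ and $\xi'$ are decomposable.

The number $\theta=\omega(\xi')$ lies in $(0,1)$. Hence $\xi'=\theta\widehat Y$ and $\xi''=(1-\theta)\widehat W$ for matrices $Y,W\in\cpc K$ with smaller supports. By Lemma \ref{lem:segment}, $X$ lies on a rank-one segment between $Y$ and $W$. This completes the induction.

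For the last claim, consider the $m$ vectors $\sum_i(x_i)_k\,v_i$, $k=1,\dots,m$. Their wedge product is $\sum_I\Delta_Iv_I=\sum_I\Delta_I^2\widehat P_I$. After normalization, this equals $\widehat X$ for a matrix $X$ whose barycentric coordinates are all positive.
\end{proof}

The matrix $X$ in the last step is the least squares fit to the data $(x_i,y_i)$. Its expression as an average of the interpolants $P_I$ goes back to Jacobi; see \cite{BT90}.

\begin{example}\label{ex:moment}
Take $v_i=(1,t_i,\dots,t_i^{n+m-1})$ with $t_1<\dots<t_{n+m}$. All the $\Delta_I$ are positive, so $\crc P$ is a projective image of the totally nonnegative Grassmannian \cite{Pos06}. For $n=m=2$ the six matrices are
\[
P_{ij}=\begin{pmatrix}-t_it_j&t_i+t_j\\-t_it_j(t_i+t_j)&t_i^2+t_it_j+t_j^2\end{pmatrix},\qquad 1\le i<j\le4 .
\]
Their hull is a four-dimensional body cut out by six quadratic inequalities.
\end{example}

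\begin{remark}
By \eqref{eq:interior} and \eqref{eq:vI}, the interior of $\crc P$ consists of the $m$-planes whose Pl\"ucker coordinates in the basis $(v_i)$ have the signs of the $\Delta_I$. This is the realization space of the uniform oriented matroid of $x_1,\dots,x_{n+m}$. Mn\"ev's universality theorem \cite{Mn88} therefore applies. Already for $m=3$, the interior of a semialgebraic rank-one convex hull can be homotopy equivalent to any given nonempty set defined by finitely many strict polynomial inequalities with integer coefficients.
\end{remark}

\section{Removing the rank-one connections}\label{sec:stable}

We now push the points of an interpolation set outwards along rank-one lines, so that the old hull moves into the interior of the new one. The mechanism is that interior points propagate along rank-one segments. Arguments of this type are used in \cite{Ki01,Ki03}, and we include a proof of the version we need.

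\begin{lemma}\label{lem:spike}
Let $Y$ and $W$ be rank-one connected and let $\rho>0$. Then every point of $(Y,W)$ is an interior point of $\clc\big(\{Y\}\cup B(W,\rho)\big)$.
\end{lemma}
\begin{proof}
Call this hull $L$. We may assume that $Y=0$ and $W=a\otimes b$. Fix $0<t<1$, and let $E$ be a matrix with $|E|=\eps^2$, where $\eps>0$ is small. For $j=1,\dots,m$ put $\beta_j=\eps e_j$ and $\alpha_j=\frac{m}{t\eps}Ee_j$, and define
\[
C_{2j-1}=(a+\alpha_j)\otimes(b+\beta_j),\qquad C_{2j}=(a-\alpha_j)\otimes(b-\beta_j).
\]
Each $C_k$ has rank one and equals $W+O(\eps)$. Let $X_0=0$ and $X_k=X_{k-1}+\frac t{2m}C_k$. Then
\[
X_{2m}=tW+\frac tm\sum_{j=1}^m\alpha_j\otimes\beta_j=tW+E .
\]
For $1\le k\le 2m$, the point
\[
W_k=X_{k-1}+\Big(1-\frac{(k-1)t}{2m}\Big)C_k=W+O(\eps)
\]
lies in $B(W,\rho)$ when $\eps$ is small. Since $kt<2m$, the point $X_k$ lies on the rank-one segment $(X_{k-1},W_k)$. By induction $X_k\in L$ for all $k$, so $tW+E\in L$. The case $E=0$ is immediate.
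\end{proof}

To use this lemma we need one vertex that is rank-one connected to an interior point. An interpolation set has no such vertex: if $X$ is rank-one connected to $P_I$, then $\lambda_J(X)=0$ whenever $J$ contains two indices outside $I$. The next lemma removes this obstacle by moving a single vertex $\min(n,m)$ times.

\begin{lemma}\label{lem:seed}
Let $r=\min(n,m)$. There are an interpolation set $P$, with hull $H=\crc P$, and matrices $S_0,\dots,S_r$ and $Q_0,\dots,Q_{r-1}$ such that
\begin{enumerate}
\item $S_0=P_{I_0}$;
\item for $0\le k<r$, the matrices $S_{k+1}$ and $Q_k$ are rank-one connected, and $S_k\in(S_{k+1},Q_k)$;
\item $Q_k\in H$ for all $k$, and $Q_{r-1}\in\inter H$.
\end{enumerate}
\end{lemma}
\begin{proof}
We build the chain first and choose $P$ afterwards. Given rank-one matrices $C_k=a_k\otimes b_k$, $0\le k<r$, put
\[
S'_k=-\sum_{j<k}C_j,\qquad Q'_k=S'_k+C_k .
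\]
Then $S_0'=0$, and $S_k'$ is the midpoint of the rank-one segment $(S'_{k+1},Q'_k)$. Moreover,
\[
Q'_{k+1}=Q'_k+C_{k+1}-2C_k .
\]

We choose the $C_k$ so that all maximal minors of the matrices $(a_0,\dots,a_k)$ and $(b_0,\dots,b_k)$ are nonzero. Start with $a_0$ and $b_0$ having no zero entries. Given $C_0,\dots,C_k$, a generic pair $(a_{k+1},b_{k+1})$ preserves this condition. We take such a pair so close to $(2a_k,b_k)$ that every nonzero minor of $Q'_k$ keeps its sign in $Q'_{k+1}$.

The minors of $Q'_k$ of order $k+1$ are, up to sign, products of the maximal minors above, so they are nonzero. By induction, all minors of $Q'_k$ of order at most $k+1$ are nonzero. Thus all minors of $Q\coloneqq Q'_{r-1}$ are nonzero, and each minor of each $Q_k'$ is either zero or has the same sign as in $Q$. Scaling by $t>0$ does not change these signs, so
\begin{equation}\label{eq:signs}
\big(\widehat{tQ'_k}\big)_I\,\widehat Q_I\ge0\quad\text{for all }I,\ k\text{ and }t>0,
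\end{equation}
with strict inequality when $k=r-1$.

Let $v_i=(x_i,y_i)$ be the columns of the invertible matrix
\[
g=\begin{pmatrix}\mathrm{Id}_m&Q^{\mathsf T}\\0&\mathrm{Id}_n\end{pmatrix}.
\]
The $x_i$ are the rows of $\left(\begin{smallmatrix}\mathrm{Id}\\Q\end{smallmatrix}\right)$, so $\Delta_I=\widehat Q_I\ne0$. Let $P$ be the corresponding interpolation set. By \eqref{eq:vI},
\[
(\Lambda^mg)\widehat X=\sum_I\widehat X_I\widehat Q_I\,\widehat P_I .
\]
This $m$-vector is decomposable, and $\omega$ takes on it the value $\kappa(X)=\sum_I\widehat X_I\widehat Q_I$. On the set $\{\kappa>0\}$ we can therefore define an injective map $\Theta$ by
\[
\widehat{\Theta(X)}=\frac{(\Lambda^mg)\widehat X}{\kappa(X)},\qquad\text{so that}\qquad\lambda_I(\Theta(X))=\frac{\widehat X_I\widehat Q_I}{\kappa(X)} .
\]
As $\kappa(0)=1$, we can fix $t>0$ so small that $\kappa$ is positive at all the points $tS_k'$ and $tQ'_k$. Put $S_k=\Theta(tS_k')$ and $Q_k=\Theta(tQ_k')$.

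Claim (a) holds because $\Theta(0)=P_{I_0}$. By Lemma \ref{lem:segment}, $\widehat{tS'_k}$ is the midpoint of $\widehat{tS'_{k+1}}$ and $\widehat{tQ'_k}$. Applying $\Lambda^mg$, we see that $\widehat S_k$ is a convex combination of $\widehat S_{k+1}$ and $\widehat Q_k$ with positive weights. The same lemma now gives (b). Finally, (c) follows from \eqref{eq:signs} and Proposition \ref{prop:interp}.
\end{proof}

We keep $P$, $H$, $S_k$ and $Q_k$ fixed for the rest of the section. Consider the graph whose vertices are the index sets $I$, two of them being adjacent if they share $m-1$ elements. It is connected. Choose a spanning tree with root $I_0$, and let $I^-$ denote the parent of $I\neq I_0$. Define
\[
Z_{I_0}=S_r,\qquad Z_I=2P_I-P_{I^-}\quad(I\ne I_0).
\]
For $\delta>0$, let $\mathcal N_\delta$ be the set of tuples $K=(K_I)$ with $|K_I-Z_I|<\delta$ for all $I$.

\begin{proposition}\label{prop:stable}
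There is $\delta>0$ such that the open $\delta$-neighborhood $V$ of $H$ has the following properties for every $K\in\mathcal N_\delta$.
\begin{enumerate}
\item $V\subset\crc K$.
\item Each $K_I$ is rank-one connected to a point of $V$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $G$ be the set of matrices $A$ for which there is $\delta>0$ with
\[
B(A,\delta)\subset\clc(H\cup K)\qquad\text{for all }K\in\mathcal N_\delta .
\]
The set $G$ is open and contains $\inter H$. It is lamination convex, because a translate of a rank-one segment is a rank-one segment. We claim that
\begin{equation}\label{eq:propagate}
W\in G,\quad Y\in H\cup\{Z_I\}_I,\quad\rank(W-Y)=1\qquad\Longrightarrow\qquad(Y,W)\subset G .
\end{equation}
Let $\delta$ be a constant that works for $W$, and let $A\in(Y,W)$. Lemma \ref{lem:spike} gives $\rho>0$ with
\[
B(A,\rho)\subset\clc\big(\{Y\}\cup B(W,\delta/2)\big).
\]
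Put $\delta'=\frac12\min(\delta,\rho)$, and let $K\in\mathcal N_{\delta'}$. There is a matrix $E$ with $|E|<\delta'$ and $Y+E\in H\cup K$; if $Y\in H$ we take $E=0$. Translating the last inclusion by $E$, we obtain
\[
B(A,\delta')\subset B(A+E,\rho)\subset\clc\big(\{Y+E\}\cup B(W,\delta)\big)\subset\clc(H\cup K).
\]
This proves \eqref{eq:propagate}.

We now apply \eqref{eq:propagate} repeatedly. Since $Q_{r-1}\in\inter H\subset G$ and $S_r=Z_{I_0}$, we get $S_{r-1}\in G$. If $S_{k+1}\in G$, then $S_k\in G$, because $Q_k\in H$. Hence $P_{I_0}=S_0\in G$. Next, $P_I$ lies on the rank-one segment $(Z_I,P_{I^-})$, so $P_{I^-}\in G$ implies $P_I\in G$. Following the tree from its root, we find $P\subset G$. By Proposition \ref{prop:interp},
\[
H=\clc P\subset G .
\]
As $H$ is compact, there is a single $\delta>0$ whose neighborhood $V$ satisfies
\begin{equation}\label{eq:regenerate}
V\subset\clc(H\cup K)\qquad\text{for all }K\in\mathcal N_\delta .
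\end{equation}

It remains to remove $H$ from the right-hand side. Let $f$ be rank-one convex and let $f_\eps(X)=f(X)+\eps|X|^2$, with $\eps>0$. Suppose that $f_\eps$ attains its maximum over $H$ at $A$. This function is strictly convex on rank-one lines and $V$ is a neighborhood of $A$, so $f_\eps(A')>f_\eps(A)$ for some $A'\in V$. By \eqref{eq:regenerate},
\[
f_\eps(A)<f_\eps(A')\le\max\big\{f_\eps(A),\ \max_Kf_\eps\big\}.
\]
Therefore $\max_Hf_\eps<\max_Kf_\eps$. Letting $\eps\to0$ gives $H\subset\crc K$, and then \eqref{eq:regenerate} gives (a).

For (b), note that $Z_I$ is rank-one connected to a point $Y\in H$, namely $Q_{r-1}$ or $P_I$. So $K_I$ is rank-one connected to $Y+(K_I-Z_I)\in V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Take $\delta$ and $V$ from Proposition \ref{prop:stable}. Let $\mathcal O$ be the set of tuples in $\mathcal N_\delta$ all of whose differences $K_I-K_J$, $I\ne J$, have rank $\min(n,m)\ge2$. This set is open and dense in $\mathcal N_\delta$. Fix $K\in\mathcal O$. We already know that $V\subset\crc K$, and we now construct an in-approximation of $K$.

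Let $W_I\in V$ be rank-one connected to $K_I$, and put
\[
K_I(t)=K_I+t(W_I-K_I).
\]
Choose $1>t_1>t_2>\cdots$ tending to $0$, so small that each tuple $K(t_k)$ lies in $\mathcal N_\delta$. The point $K_I(t_k)$ belongs to the rank-one segment $(K_I(t_{k+1}),W_I)$, and $V\subset\crc K(t_{k+1})$. By Lemma \ref{lem:spike}, $K_I(t_k)$ is an interior point of $\crc K(t_{k+1})$. So there are radii $\rho_k\to0$ such that
\[
U_k\coloneqq\bigcup_IB(K_I(t_k),\rho_k)\subset\crc K(t_{k+1})\subset\crc U_{k+1}\qquad(k\ge1).
\]
Also $U_0\coloneqq V\subset\crc K(t_1)\subset\crc U_1$. The sets $U_k$ converge to $K$. Theorem \ref{thm:MS} now yields a solution of \eqref{eq:inclusion} for every $A\in V$.

Finally, $\cpc K$ has nonempty interior, so the proof of part (a) shows that $\widehat K$ is a basis. By \eqref{eq:average}, any solution satisfies $|\{\nabla u=K_I\}\cap\Omega|=\lambda_I(A)|\Omega|$. This is positive by \eqref{eq:interior}.
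\end{proof}

\section{Generic sets below the threshold}\label{sec:generic}

For a finite set $K$, let
\[
\mathcal Y_K=\{X\in\M\colon\widehat X\in\operatorname{span}\widehat K\}.
\]
This is a linear section of the Grassmannian, and it contains all the hulls of $K$. The rank-one convex hull can only be nontrivial if this section contains a line through a point of $K$.

\begin{lemma}\label{lem:noline}
If no rank-one line through a point of $K$ is contained in $\mathcal Y_K$, then $\crc K=K$.
\end{lemma}
\begin{proof}
Let $F(X)$ be the component of $\widehat X$ orthogonal to $\operatorname{span}\widehat K$, so that $\mathcal Y_K=\{F=0\}$. The polynomial map $F$ is affine on rank-one lines. The hypothesis thus says that $\mathrm dF_A(C)\neq0$ for all $A\in K$ and all $C$ of rank one. By compactness, the same holds for all $A$ in an open neighborhood $O$ of $K$.

Let $A\in O\cap\crc K$. For large $M$, the quadratic function
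\[
q(X)=M\,|\mathrm dF_A(X-A)|^2-|X-A|^2
\]
is rank-one convex. For $X\in\mathcal Y_K$ we have $F(X)=F(A)=0$, so $|\mathrm dF_A(X-A)|$ is bounded by a multiple of $|X-A|^2$ near $A$. Hence the restriction of $q$ to $\crc K$ has a strict local maximum at $A$. Theorem \ref{thm:local} gives $A\in K$.

It follows that $(\crc K)\setminus K=(\crc K)\setminus O$ is compact. If this set were nonempty, we could choose in it a point $A$ of largest norm. The affine function $|X|^2-|X-A|^2$, restricted to $\crc K$, would then have a strict local maximum at $A$. This contradicts Theorem \ref{thm:local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
We work over $\mathbb C$. This suffices, because real tuples are Zariski dense. Let $\mathbb G\subset\PP^{D-1}$ be the Grassmannian, the closure of the set of points $[\widehat X]$. It is irreducible of dimension $nm$, and it spans $\PP^{D-1}$. The rank-one lines through $K_1$ sweep out a cone $\Sigma\subset\mathbb G$, with vertex $[\widehat K_1]$ and base $\PP^{n-1}\times\PP^{m-1}$.

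Let $L_k$ be the projective span of $[\widehat K_1],\dots,[\widehat K_k]$, and consider the condition
\begin{equation}\label{eq:general}
\dim L_k=k-1\quad\text{and}\quad L_k\cap\Sigma=\{[\widehat K_1]\}.
\end{equation}
It is Zariski open in $(K_1,\dots,K_k)$, since the base of the cone is a projective variety. We show by induction that it holds generically for all $k\le D-(n+m-1)$. The case $k=1$ is clear.

Let $\pi_k$ be the projection from $L_k$ to $\PP^{D-1-k}$. For general points $K_1,\dots,K_k$, the closure $\mathbb G_k$ of the image of $\mathbb G$ satisfies
\[
\dim\mathbb G_k=\min(nm,\ D-1-k).
\]
Indeed, if projecting an irreducible variety from a general point of it lowers its dimension, then the variety contains the line through any two of its points. It is then linear, and since each $\mathbb G_k$ spans its ambient space, it must be the whole space.

Suppose that \eqref{eq:general} holds and that $k\le D-n-m$. Since also $nm\geq n+m-1$, we have $\dim\mathbb G_k\ge n+m-1$. On the other hand, $\pi_k$ contracts the lines of $\Sigma$, so the image of $\Sigma$ has dimension at most $n+m-2$. A general point $[\widehat K_{k+1}]$ therefore lies outside $L_k$ and projects outside the image of $\Sigma$. This is \eqref{eq:general} for $k+1$.

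The same argument applies with any $K_j$ in place of $K_1$. So a generic set of $N\le D-(n+m-1)$ matrices satisfies the hypothesis of Lemma \ref{lem:noline}, which proves the first claim.

For the second claim we use the trisecant lemma \cite[Proposition 2.6]{CC02}. It states that if an irreducible variety of codimension $c$ spans its projective space, then the span of $N\le c$ general points of the variety meets it in those points only. Here $c=D-1-nm$. Thus $\mathcal Y_K=K$, and \eqref{eq:chain} gives $\cqc K=K$.
\end{proof}

\section{Symmetric matrices}\label{sec:sym}

Minors of symmetric matrices satisfy linear relations. The vectors $\widehat X$ with $X\in\Sym_n$ span the primitive part of $\Lambda^n\R^{2n}$, see \cite[Section 17.2]{FH91}, which has dimension
\begin{equation}\label{eq:catalan}
\binom{2n}{n}-\binom{2n}{n-2}=\Cat_{n+1}.
\end{equation}
To attain this bound, we replace interpolation sets by planar electrical networks.

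Place the nodes $0,1,\dots,n$ in this order on a circle. A partition $\pi$ of the nodes is \emph{noncrossing} if its blocks have disjoint convex hulls. There are $\Cat_{n+1}$ such partitions. Identify $\R^n$ with the functions on the nodes that vanish at $0$. Let $L_\pi$ be the subspace of functions that are constant on each block, and let $\Pi_\pi\in\Sym_n$ be the orthogonal projection onto $L_\pi$. The role of noncrossing partitions as degenerate networks is known from \cite{La18}.

\begin{proposition}\label{prop:network}
The rank-one convex hull of the matrices $\Pi_\pi$ has nonempty interior in $\Sym_n$.
\end{proposition}
\begin{proof}
Consider a connected graph embedded in the disc, with boundary nodes $0,\dots,n$, edge set $E$ and conductances $c\in(0,\infty)^E$. For a function $\phi$ on its vertices with $\phi(0)=0$, let $R\phi\in\R^n$ denote the boundary values and let
\[
\mathcal E_c(\phi)=\sum_{e=\{p,q\}\in E}c_e\,(\phi(p)-\phi(q))^2 .
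\]
The \emph{response matrix} $\Lambda(c)\in\Sym_n$ is defined by $\langle\Lambda(c)\psi,\psi\rangle=\min\{\mathcal E_c(\phi)\colon R\phi=\psi\}$. By \cite{CIM98}, the graph can be chosen so that the matrices $\Lambda(c)$ fill an open subset of $\Sym_n$. The same then holds for $X(c)=(\mathrm{Id}+\Lambda(c))^{-1}$. We show that every $X(c)$ lies in the hull.

For $j\in\R^n$ we have
\begin{equation}\label{eq:variational}
\langle X(c)j,j\rangle=\max_\phi\big\{2\langle j,R\phi\rangle-|R\phi|^2-\mathcal E_c(\phi)\big\}.
\end{equation}
Thus $X(c)=RM(c)^{-1}R^{\mathsf T}$, where $M(c)$ is the positive definite matrix of the quadratic form $|R\phi|^2+\mathcal E_c(\phi)$. Changing a single conductance changes $M(c)$ by a multiple of a fixed rank-one matrix. By the Sherman--Morrison formula, $X(c)$ then moves monotonically along a rank-one line, or stays fixed. Treating the edges one at a time, we obtain for all small $\eps$
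\begin{equation}\label{eq:corners}
X(c)\in\clc\big\{X(c')\colon c'\in\{\eps,1/\eps\}^E\big\}.
\end{equation}

Fix $E'\subset E$, and let $c'$ equal $1/\eps$ on $E'$ and $\eps$ elsewhere. Let $\pi$ be the partition of the boundary nodes given by connectivity in $E'$. It is noncrossing by planarity. We claim that $X(c')\to\Pi_\pi$ as $\eps\to0$.

Testing \eqref{eq:variational} with functions that are constant along the edges of $E'$ shows that the lower limit of $\langle X(c')j,j\rangle$ is at least
\[
\max_{\psi\in L_\pi}\big\{2\langle j,\psi\rangle-|\psi|^2\big\}=\langle\Pi_\pi j,j\rangle .
\]
Conversely, the maximum in \eqref{eq:variational} is nonnegative, so the maximizer satisfies $|R\phi|\le2|j|$ and $\mathcal E_{c'}(\phi)\le|j|^2$. Hence $R\phi$ is within distance $O(\sqrt\eps)$ of $L_\pi$, which gives the matching upper bound.

Since rank-one convex functions are continuous, the proposition follows from \eqref{eq:corners} by letting $\eps\to0$.
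\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
Suppose that $K\subset\Sym_n$ has fewer than $\Cat_{n+1}$ elements. By \eqref{eq:catalan}, some linear combination of the coordinates of $\widehat X$ vanishes on $K$ but not on all of $\Sym_n$. It vanishes on $\crc K$, which therefore has empty interior. In view of Proposition \ref{prop:network}, it remains to remove the rank-one connections.

Call two noncrossing partitions adjacent if one arises from the other by merging two blocks. The corresponding projections are then rank-one connected. The resulting graph is connected, and it contains a cycle because $n\ge2$. We can therefore choose for each $\pi$ a neighbor $\pi^-$ so that the edges $\{\pi,\pi^-\}$ are pairwise distinct. Set
\[
K_\pi=\Pi_\pi+s_\pi(\Pi_\pi-\Pi_{\pi^-}),\qquad s_\pi>0 .
\]

Orthogonal projections are extreme points of $\{0\le X\le\mathrm{Id}\}$, so a line contains at most two of them. Hence the points $K_\pi$ move on pairwise distinct rank-one lines. A sum of two linearly independent symmetric rank-one matrices has rank two. So three non-collinear symmetric matrices are never pairwise rank-one connected. It follows that for $\pi\ne\pi'$, the condition $\rank(K_\pi-K_{\pi'})\le1$ defines a proper algebraic subset of the $(s_\pi,s_{\pi'})$-plane. For generic parameters, $K=\{K_\pi\}$ thus consists of $\Cat_{n+1}$ matrices without rank-one connections.

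Let $f$ be rank-one convex, and choose $\pi$ with $f(\Pi_\pi)$ maximal. The matrix $\Pi_\pi$ lies on the rank-one segment $(K_\pi,\Pi_{\pi^-})$, and $f(\Pi_{\pi^-})\le f(\Pi_\pi)$. Convexity along this segment gives $f(\Pi_\pi)\le f(K_\pi)$. So $\crc K$ contains all the projections, and with them their hull.
\end{proof}

\section{Open questions}\label{sec:open}

Question \ref{q:main} is settled, but a small gap remains if one only asks for a nontrivial hull. Let $N_*$ be the least $N$ for which an open set of $N$-tuples satisfies $\crc K\ne K$. Theorems \ref{thm:main} and \ref{thm:generic} give
\[
D-(n+m-2)\le N_*\le D .
\]

\begin{question}
Is $N_*=D-(n+m-2)$? In particular, does an open set of seven-point configurations in $\R^{3\times2}$ have nontrivial rank-one convex hulls?
\end{question}

A positive answer would give the analogue of Tartar's square in every dimension.

The proof of Lemma \ref{lem:spike} uses non-symmetric matrices, and the lemma fails inside $\Sym_n$. This is why Theorem \ref{thm:sym} stops at the hull.

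\begin{question}
For $n\ge3$, is there a set of $\Cat_{n+1}$ symmetric matrices without rank-one connections for which \eqref{eq:inclusion} is solvable for all $A$ in an open subset of $\Sym_n$?
\end{question}

Finally, interpolation matrices can be formed from more than $n+m$ data points. For points on the moment curve, as in Example \ref{ex:moment}, the splitting in Proposition \ref{prop:interp} shows that their lamination hull contains the corresponding amplituhedron \cite{AT14}, which is semialgebraic.

\begin{question}
Is the amplituhedron equal to the rank-one convex hull of these matrices?
\end{question}

\end{document}
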